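\documentclass[leqno,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\pa}{\partial}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}

\begin{document}
\title{\bf\large On the global $W^{2,2}$-regularity of shear thinning flows\\
with large data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the $p$-Stokes system, $1<p<2$, in a smooth bounded domain of
$\R^3$ under the no-slip condition. We show that the velocity has
square integrable second derivatives, up to the boundary, whenever
$p>4/3$. More generally, for every $1<p<2$ it belongs to $W^{2,q}$ for
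all $q<3p/2$. The force may be arbitrarily large, and the degenerate
case is included. The classical estimates stop at $q=3p/(p+1)<2$, even
in the interior. The main tool is a coercivity inequality for the
pairing of the stress with derivatives of the strain of any order
between $2$ and $p+1$.
\end{abstract}

\section{Introduction}
This paper deals with the second derivatives of solutions to two
systems with $p$-structure, $1<p<2$, in a bounded domain
$\Om\subset\R^3$. Given a constant $\mu\ge0$, set
\[
S(A)=(\mu+|A|)^{p-2}A\,,\qquad \cD u=\tfrac12(\nabla u+\nabla u^T)\,.
\]
The first system is the ``generalized Stokes system''
\begin{equation}\label{stokes}
-\nabla\cdot S(\cD u)+\nabla\pi=f\,,\qquad \nabla\cdot u=0\,,
\end{equation}
which governs slow steady flows of shear thinning fluids. The second,
and easier, one is the ``symmetric gradient system''
\begin{equation}\label{sym}
-\nabla\cdot S(\cD u)=f\,.
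\end{equation}
In both cases we impose
\begin{equation}\label{bc}
u_{|\pa\Om}=0\,.
\end{equation}

Beir\~ao da Veiga and Crispo \cite{BC} proved global $W^{2,2}$ and
$W^{2,q}$ estimates, in suitable ranges of $p<2$, for the analogue of
\eqref{sym} with $\nabla u$ in place of $\cD u$. They pointed out that
global $W^{2,2}$-regularity for \eqref{stokes} is an open problem; see
also \cite{BCG}. We address the shear thinning case of this problem.
For $p>2$, which we do not consider, see \cite{MNR,BKR}.

For $p<2$ there are two separate obstacles. The first is already present
in the interior. Testing with second derivatives of $u$ bounds the
weighted integral
\begin{equation}\label{nat}
\int(\mu+|\cD u|)^{p-2}|\nabla\cD u|^2\,dx\,,
\end{equation}
and this yields only $u\in W^{2,3p/(p+1)}$, see \cite{NW}. The exponent
is less than $2$ for each $p<2$. For \eqref{sym} the bound on
\eqref{nat} holds up to the boundary \cite{BR2}. The second obstacle is
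the pressure. It enters the equations for the normal derivatives
multiplied by the unbounded factor $(\mu+|\cD u|)^{2-p}$, and the global
exponents obtained for \eqref{stokes} in \cite{B1,B2,Be,BR1} are smaller
than $3p/(p+1)$. Square integrability is known for small forces
\cite{CG}, for planar flows with $p>3/2$ \cite{KMS}, and for a full
gradient variant in the whole space with $p$ near $2$ \cite{CM}.

We prove that $u\in W^{2,q}(\Om)$ for all $q<3p/2$ and all $1<p<2$. In
particular, \emph{the $W^{2,2}$ problem has a positive answer for
$4/3<p<2$}, with no restriction on the size of the data. To our
knowledge this is new even in the interior. We do not settle the case
$q=2$, $p\le4/3$. Moreover, unlike \cite{BC}, we ask for a fraction of a
derivative on $f$. The two obstacles are removed as follows.

\emph{Tangential derivatives.} Roughly speaking, we test with
$|\pa|^\beta u$, where $\pa$ is a tangential derivative and $\beta>2$.
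This test function is linear in $u$ and divergence free, so the pressure
drops out. We show that, for $2<\beta<p+1$,
\begin{equation}\label{model}
\int S(A)\cdot|\pa|^\beta A\,dx\ \ge\
c\int(\mu+|A|)^{p-\beta}|\pa A|^\beta\,dx\,.
\end{equation}
For $\beta\le2$ the positivity of the left-hand side is classical
(Stroock--Varopoulos; see also \cite{CC}) and comes from the sign of the
kernel. For $\beta>2$ this sign is lost, and the results we know of on
higher order operators, \cite{LM,LS}, contain counterexamples to
positivity. Our proof works with pairs of level sets. It is akin to the
use of inverse distribution functions and Jensen's inequality in
one-dimensional aggregation equations \cite{BCC}.

\emph{Normal derivatives.} As in \cite{MNR,B1,BC}, we recover these from
the equations. To avoid any loss, we estimate the pressure separately on
each set where $\mu+|\cD u|$ is comparable to a given number. There we
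split the stress into a large and a small part. The small part is
supported elsewhere, and its contribution can be absorbed.

\section{Notation and statement of the main results}
The domain $\Om\subset\R^3$ is bounded and of class $C^\infty$, and
$1<p<2$. We write $\|\cdot\|_q$ and $\|\cdot\|_{\sigma,q}$ for the norms
of $L^q(\Om)$ and $W^{\sigma,q}(\Om)$, where $\sigma$ may be fractional.
Further, $q'=q/(q-1)$ and $q^*=3q/(3-q)$. Constants $C$ do not depend on
$\mu$, $f$ or $u$. The following properties of $S$ are standard:
\begin{equation}\label{mono}
\begin{gathered}
(S(A)-S(B))\cdot(A-B)\ge C^{-1}(\mu+|A|+|B|)^{p-2}|A-B|^2,\\
|S(A)-S(B)|\le C|A-B|^{p-1}.
\end{gathered}
\end{equation}
If $\mu>0$, then $S$ is of class $C^1$ and
\begin{equation}\label{ell}
S'(A)B\cdot B\ge(p-1)(\mu+|A|)^{p-2}|B|^2,\qquad
|S'(A)B|\le(\mu+|A|)^{p-2}|B|\,.
\end{equation}
We use Korn's inequality in the following form: if $v\in W^{1,p}_0(\Om)$
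and $\cD v\in L^q(\Om)$, $1<q<\infty$, then
$\|\nabla v\|_q\le C\|\cD v\|_q$.

\begin{definition}
Let $V_p$ be $W^{1,p}_0(\Om)$ for system \eqref{sym}, and its subspace of
divergence free fields for system \eqref{stokes}. A {\rm weak solution}
is a field $u\in V_p$ such that
\begin{equation}\label{weak}
\int_\Om S(\cD u)\cdot\nabla v\,dx=\int_\Om f\cdot v\,dx
\qquad\text{for all }v\in V_p\,.
\end{equation}
\end{definition}

For $f\in L^{(p^*)'}(\Om)$ there is exactly one weak solution, and the
choice $v=u$ gives
\begin{equation}\label{energy}
N:=\|\,\mu+|\cD u|\,\|_p\le C\big(\mu+\|f\|_{(p^*)'}^{\frac1{p-1}}\big).
\end{equation}
For \eqref{stokes} there is an associated pressure $\pi\in L^{p'}(\Om)$
with mean value zero. In the next three statements $u$ is the weak
solution of either \eqref{stokes}, \eqref{bc} or \eqref{sym}, \eqref{bc}.

\begin{theorem}\label{T1}
Let $\frac43<p<2$, $\mu\ge0$, and $f\in W^{\sigma,2}(\Om)$ with
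$1-\frac p2<\sigma<1$. Then $u\in W^{2,2}(\Om)$, and
\[
\|u\|_{2,2}\le C\big(\mu+\|f\|_{\sigma,2}^{\frac1{p-1}}\big).
\]
\end{theorem}

This is the case $q=2$ of a result which holds for all $p\in(1,2)$. Set
\[
\sigma(q)=1+p-\frac{3p}q\,,\qquad
\frac1{r(q)}=\frac{p-1}q+\frac{2-p}3\,.
\]
The exponent $r(q)$ is the one that appears in \cite{BC}.

\begin{theorem}\label{T2}
Let $1<p<2$, $\mu\ge0$, $\frac{3p}{p+1}<q<\frac{3p}2$ and
$\sigma(q)<\sigma<1$. If $f\in W^{\sigma,q'}(\Om)\cap L^{r(q)}(\Om)$,
then $u\in W^{2,q}(\Om)$, and
\begin{equation}\label{main}
\|u\|_{2,q}\le C\Big(\mu+\big(\|f\|_{\sigma,q'}+\|f\|_{r(q)}\big)^{\frac1{p-1}}\Big).
\end{equation}
For system \eqref{stokes} with $\mu>0$, also $\pi\in W^{1,q}(\Om)$.
\end{theorem}

\begin{corollary}\label{C1}
Let $1<p<2$, $\mu\ge0$ and $f\in W^{1,2}(\Om)$. Then $u\in W^{2,q}(\Om)$
for all $q<\frac{3p}2$. Hence $\nabla u\in L^t(\Om)$ for
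$t<\frac{3p}{2-p}$, and $u\in C^{0,\alpha}(\overline\Om)$ for
$\alpha<2-\frac2p$.
\end{corollary}

The convective term can be added when it is subcritical.

\begin{corollary}\label{C2}
Let $\frac95<p<2$, and let $\mu$ and $f$ be as in Theorem \ref{T1}. Then
the system
\[
-\nabla\cdot S(\cD u)+(u\cdot\nabla)u+\nabla\pi=f\,,\qquad\nabla\cdot u=0\,,
\]
with condition \eqref{bc}, has a solution $u\in W^{2,2}(\Om)$.
\end{corollary}

\section{An inequality of order higher than two: $\mu>0$}
We need a version of \eqref{model} which is suited to curved boundaries
and to functions with only one derivative.

A vector field $X\in C^\infty(\overline\Om)$ is called \emph{admissible}
if it is divergence free and tangent to $\pa\Om$. Its flow $\Phi_h$,
$h\in\R$, consists of measure preserving diffeomorphisms of
$\overline\Om$. We write
\[
Xw=(X\cdot\nabla)w\,,\qquad \delta_hw=w\circ\Phi_h-w\,,
\]
acting on Cartesian components. The usual facts on difference quotients
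hold. Namely, let $w\in L^t(\Om)$, $1<t<\infty$. Then $Xw\in L^t(\Om)$ if
and only if $\|\delta_hw\|_t=O(|h|)$. In this case
$\|\delta_hw\|_t\le|h|\,\|Xw\|_t$ and $\delta_hw/h\to Xw$ in $L^t$.
Moreover, for a.e.\ $x$, the function $h\mapsto w(\Phi_hx)$ has a locally
absolutely continuous representative, with derivative $(Xw)(\Phi_hx)$.

\begin{theorem}\label{T3}
Let $\mu>0$, $0<b<p-1$ and $\beta=2+b$. Let $X$ be admissible and let $A$
be a tensor field with $A,\,XA\in L^p(\Om)$. Set
\[
G(h)=\int_\Om\delta_h\big(S(A)\big)\cdot\delta_hA\,dx\,,\qquad
E=\int_\Om S'(A)XA\cdot XA\,dx\,,
\]
and assume that $E<\infty$. Then, with $C=C(p,b)$,
\begin{equation}\label{key}
\int_\Om(\mu+|A|)^{p-\beta}|XA|^\beta\,dx\le
C\,\liminf_{\epsilon\to0}\int_\epsilon^\infty
\frac{h^2E-G(h)}{h^{3+b}}\,dh\,.
\end{equation}
\end{theorem}

For translations and smooth periodic $A$, the limit in \eqref{key} is a
positive multiple of the left-hand side of \eqref{model}, by Parseval's
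identity.

We begin with scalar functions. Put
\[
\phi(t)=|t|^{p-2}t\,,\qquad k(t,\tau)=(\phi(t)-\phi(\tau))(t-\tau)\,,
\]
and, for $h>0$,
\[
\rho_h(z)=\int_{|z|}^\infty\Big(\frac h\ell-1\Big)_+d\ell\,.
\]
Then $\rho_h(z)=h\rho_1(z/h)$ and $\int_\R\rho_h\,dz=h^2$. Below,
integrands which contain a derivative as a factor are set equal to zero
where that derivative vanishes.

\begin{lemma}\label{cross}
If $a$ is absolutely continuous on $[0,H]$ and $0<h<H$, then
\[
\int_0^{H-h}k\big(a(x),a(x+h)\big)\,dx\le
\int_0^H|a'|^2\int_\R\phi'\big(a+z|a'|\big)\rho_h(z)\,dz\,dx\,.
\]
\end{lemma}

\begin{proof}
For $t<\tau$ we have
\[
k(t,\tau)=\iint_{t<\lambda<\nu<\tau}
\big(\phi'(\lambda)+\phi'(\nu)\big)\,d\lambda\,d\nu\,.
\]
Hence the left-hand side of the lemma equals
$\iint_{\lambda<\nu}(\phi'(\lambda)+\phi'(\nu))J(\lambda,\nu)\,d\lambda\,d\nu$.
Here $J(\lambda,\nu)$ is the measure of the set of those $x$ for which
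one of the numbers $a(x)$, $a(x+h)$ is below $\lambda$ and the other is
above $\nu$.

For such an $x$, the interval $[x,x+h]$ contains a \emph{crossing}, that
is, a component $I$ of $\{\lambda<a<\nu\}$ at whose endpoints $a$ takes
the two values $\lambda$ and $\nu$. The points $x$ such that
$I\subset[x,x+h]$ form a set of measure at most $(h-|I|)_+$. Since
$\int_I|a'|\,dx\ge\nu-\lambda$,
\[
(h-|I|)_+\le\int_I\Big(\frac{h|a'|}{\nu-\lambda}-1\Big)_+dx\,.
\]
The crossings are disjoint. Therefore
\[
J(\lambda,\nu)\le\int_{\{\lambda<a<\nu\}}
\Big(\frac{h|a'|}{\nu-\lambda}-1\Big)_+dx\,.
\]
We insert this bound and integrate first in $\lambda$ and $\nu$. At a
point where $v=|a'|>0$, the substitution $\lambda=a-vz_1$,
$\nu=a+vz_2$ gives
\[
v^2\int_0^\infty\!\!\int_0^\infty\big(\phi'(a-vz_1)+\phi'(a+vz_2)\big)
\Big(\frac h{z_1+z_2}-1\Big)_+dz_1\,dz_2\,,
\]
which equals $v^2\int_\R\phi'(a+vz)\rho_h(z)\,dz$.
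\end{proof}

The restriction on $b$ comes from the next lemma, which is the classical
superharmonicity of Riesz kernels.

\begin{lemma}\label{riesz}
Let $\omega(y)=2-(1+y)^{p-2}-|1-y|^{p-2}$ for $y>0$. There is $y_0>1$ such
that $\omega<0$ on $(0,y_0)$ and $\omega>0$ on $(y_0,\infty)$. If
$0<b<p-1$, then
\[
c_b:=\int_0^\infty\omega(y)\,y^{-1-b}\,dy>0\,.
\]
\end{lemma}

\begin{proof}
On $(0,1)$ the function $\omega$ is negative by convexity. On
$(1,\infty)$ it increases from $-\infty$ to $2$. Next,
$c_b=\int_\R(1-|y|^{p-2})|1-y|^{-1-b}dy$, and this integral converges
absolutely. Replacing $y$ by $1/y$ on $\{|y|>1\}$ we get
\[
c_b=\int_{-1}^1\frac{(1-|y|^{2-p})\,(|y|^{b-1}-|y|^{p-2})}{|1-y|^{1+b}}\,dy\,.
\]
The integrand is positive because $b-1<p-2$.
\end{proof}

\begin{lemma}\label{scalar}
Let $b$, $\beta$ and $X$ be as in Theorem \ref{T3}. Let $a$ be a scalar
function with $a,\,Xa\in L^p(\Om)$ and
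$E_a:=\int_\Om\phi'(a)|Xa|^2dx<\infty$. Set
\[
G_a(h)=\int_\Om k(a,a\circ\Phi_h)\,dx\,,\qquad
I_\epsilon(a)=\int_\epsilon^\infty\frac{h^2E_a-G_a(h)}{h^{3+b}}\,dh\,.
\]
Then $I_\epsilon(a)\ge0$ for all $\epsilon>0$, and
$\int_\Om|a|^{p-\beta}|Xa|^\beta dx\le C\liminf_{\epsilon\to0}I_\epsilon(a)$.
\end{lemma}

\begin{proof}
Let $v=|Xa|$. Apply Lemma \ref{cross} along the trajectory starting at
$x$, and integrate over $x\in\Om$. Then divide by $H$ and let
$H\to\infty$. As the flow preserves the measure, we obtain
\begin{equation}\label{Gh}
G_a(h)\le\int_\Om v^2\int_\R\phi'(a+vz)\rho_h(z)\,dz\,dx\,.
\end{equation}
By scaling,
\[
\int_\epsilon^\infty\frac{\rho_h(z)}{h^{3+b}}\,dh
=\frac{w(|z|/\epsilon)}{|z|^{1+b}}\,,\qquad
w(t):=\int_0^t\rho_1(\tau)\,\tau^b\,d\tau\,.
\]
The function $w$ is nondecreasing, and is a positive constant for
$t\ge1$. From \eqref{Gh}, the identity $\int\rho_h=h^2$ and Tonelli's
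theorem, $I_\epsilon(a)\ge\int_\Om R_\epsilon\,dx$, where
\[
R_\epsilon=v^2\int_\R\big(\phi'(a)-\phi'(a+vz)\big)
\frac{w(|z|/\epsilon)}{|z|^{1+b}}\,dz\,.
\]
We have $v=0$ a.e.\ on $\{a=0\}$. Where $a\neq0$ and $v>0$, the
substitution $|z|=|a|y/v$ gives
\[
R_\epsilon=(p-1)|a|^{p-\beta}v^\beta\int_0^\infty
\frac{\omega(y)}{y^{1+b}}\,w\Big(\frac{|a|y}{v\epsilon}\Big)dy
\ \ge\ (p-1)\,c_b\,|a|^{p-\beta}v^\beta\,w\Big(\frac{|a|y_0}{v\epsilon}\Big).
\]
The inequality holds because $w$ is nondecreasing and $\omega$ changes
sign only at $y_0$. The right-hand side is nonnegative and increases as
$\epsilon\downarrow0$. We conclude by monotone convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
We identify tensors with vectors of $\R^9$. In the Appendix we construct
a finite positive measure $\Pi$ on $\R^9\times\R$ such that, for all
$A,B\in\R^9$,
\begin{align}
(S(A)-S(B))\cdot(A-B)&=\int k(A\cdot e+t,\,B\cdot e+t)\,d\Pi(e,t)\,,\label{R1}\\
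S'(A)B\cdot B&=\int\phi'(A\cdot e+t)\,|B\cdot e|^2\,d\Pi(e,t)\,,\label{R2}\\
(\mu+|A|)^{p-\beta}|B|^\beta&\le
C\int|A\cdot e+t|^{p-\beta}\,|B\cdot e|^\beta\,d\Pi(e,t)\,.\label{R3}
\end{align}
Let $a_{e,t}(x)=A(x)\cdot e+t$. By \eqref{R1} and \eqref{R2}, $G(h)$ and
$E$ are the $\Pi$-integrals of $G_{a_{e,t}}(h)$ and $E_{a_{e,t}}$. Thus
Lemma \ref{scalar} applies for $\Pi$-a.e.\ $(e,t)$, and the integral on
the right of \eqref{key} equals $\int I_\epsilon(a_{e,t})\,d\Pi$. Since
$I_\epsilon\ge0$, Fatou's lemma and \eqref{R3} give \eqref{key}.
\end{proof}

\begin{remark}
The range $\beta<p+1$ in \eqref{model} cannot be enlarged, if $c$ is to be
independent of $\mu$. Take a smooth periodic function $A$ of one
variable with a simple zero, and let $\mu\to0$. The left-hand side stays
bounded, while for $\beta\ge p+1$ the right-hand side diverges. We do not
claim that the exponent $3p/2$ is optimal for solutions.
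\end{remark}

\section{The tangential derivatives: $\mu>0$}
In this section and in the next one, $\mu>0$,
$f\in C^\infty(\overline\Om)$, and $u$ is the weak solution. We write
\[
A=\cD u\,,\qquad S=S(A)\,,\qquad T=\mu+|A|\,,\qquad U=(u,\nabla u)\,.
\]
Recall that $N=\|T\|_p$. We fix an admissible field $X$, and define $G$
and $E$ as in Theorem \ref{T3}.

Let $w\in L^{t'}(\Om)$ and $W\in L^t(\Om)$. By a \emph{correlation of $w$
and $W$} we mean a function of the form
\[
\gamma(h)=\int_\Om w(x)\cdot M(h,x)\,W(\Phi_hx)\,dx\,,\qquad|h|\le1\,,
\]
where $M$ is a smooth matrix which depends only on $X$. Clearly
\begin{equation}\label{c1}
|\gamma(h)-\gamma(0)|\le C\|w\|_{t'}\big(\|\delta_hW\|_t+|h|\,\|W\|_t\big).
\end{equation}
After the change of variables $x\to\Phi_{-h}x$ we also get
\begin{equation}\label{c2}
|\gamma(h)-\gamma(0)|\le C\big(\|\delta_hw\|_{t'}+|h|\,\|w\|_{t'}\big)\|W\|_t\,.
\end{equation}
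If $XW\in L^t(\Om)$, then $\gamma$ is of class $C^1$ and $\gamma'$ is a
correlation of $w$ and $(W,XW)$.

\begin{lemma}
There are a correlation $\gamma_1$ of $f$ and $U$, and a correlation
$\gamma_2$ of $S$ and $U$, such that, for $0<h\le1$,
\begin{equation}\label{ident}
G(h)=h\big(\gamma_2(h)-\gamma_2(-h)\big)
-\int_0^h\big(\gamma_1(\tau)-\gamma_1(-\tau)\big)\,d\tau\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $u_h=(\nabla\Phi_h)^{-1}\,u\circ\Phi_h$. Since $\Phi_h$ preserves the
measure, $\nabla\cdot u_h=(\nabla\cdot u)\circ\Phi_h$, and so
$u_h\in V_p$. Since $\Phi_0$ is the identity,
\[
\nabla u_h=(\nabla u)\circ\Phi_h+h\,M(h,x)\,U\circ\Phi_h
\]
with a smooth $M$. Hence \eqref{weak} gives
\[
g(h):=\int_\Om S\cdot(A\circ\Phi_h)\,dx
=\int_\Om f\cdot u_h\,dx-h\gamma_2(h)\,.
\]
The last integral is a correlation of $f$ and $u$, so its derivative
$\gamma_1$ is a correlation of $f$ and $U$. It remains to note that
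$G(h)=2g(0)-g(h)-g(-h)$.
\end{proof}

We first recover the usual tangential regularity.

\begin{lemma}\label{first}
For every admissible $X$ we have $Xu\in W^{1,p}_0(\Om)$. In particular,
$u\in W^{2,p}_{loc}(\Om)$.
\end{lemma}

\begin{proof}
Let $m(h)=\sup_{|\tau|\le h}\|\delta_\tau A\|_p$. Korn's inequality for
$\delta_\tau u\in W^{1,p}_0(\Om)$ gives
\[
\|\delta_\tau u\|_{1,p}+\|\delta_\tau U\|_p\le C\big(m(h)+hN\big),
\qquad|\tau|\le h\le1\,.
\]
By \eqref{mono} and H\"older's inequality,
$\|\delta_\tau A\|_p^2\le CN^{2-p}G(\tau)$. So \eqref{ident} and
\eqref{c1} yield
\[
m(h)^2\le C\,h\,N^{2-p}\big(\|f\|_{p'}+N^{p-1}\big)\big(m(h)+hN\big).
\]
Thus $m(h)=O(h)$, and $\delta_hu/h$ is bounded in $W^{1,p}_0(\Om)$. This
proves the first claim. For the second, let $\zeta\in C_0^\infty(\Om)$. The
fields
\begin{equation}\label{inner}
\nabla\times\big(\tfrac12\,\zeta\,e_i\times x\big),\qquad i=1,2,3,
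\end{equation}
are admissible, and equal $e_i$ on any open set where $\zeta=1$.
\end{proof}

Now we go beyond order two.

\begin{proposition}\label{tang}
Let $0<b<\sigma<p-1$, $\beta=2+b$ and $p\le q<\infty$. Assume that
$K_X:=\mu+\|\nabla u\|_q+\|X\nabla u\|_q$ is finite. Then
\begin{equation}\label{Y}
\int_\Om T^{p-\beta}|XA|^\beta\,dx\le
C\big(\|f\|_{\sigma,q'}+N^{p-1-\sigma}K_X^\sigma\big)K_X\,.
\end{equation}
By Lemma \ref{first} we may take $q=p$, so the left-hand side is always
finite.
\end{proposition}

\begin{proof}
Let $\Lambda=(\|f\|_{\sigma,q'}+N^{p-1-\sigma}K_X^\sigma)K_X$, and let
$|h|\le1$. By interpolation,
$\|\delta_hf\|_{q'}\le C|h|^\sigma\|f\|_{\sigma,q'}$. By \eqref{mono},
\[
\|\delta_hS\|_{p'}\le C\|\delta_hA\|_p^{p-1}
\le C\min\{|h|K_X,N\}^{p-1}\le C|h|^\sigma K_X^\sigma N^{p-1-\sigma}.
\]
Since $N\le CK_X$, also $\|S\|_{p'}\le CK_X^\sigma N^{p-1-\sigma}$.

The derivatives $\gamma_1'$ and $\gamma_2'$ are correlations of $f$ and of
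$S$, respectively, with $(U,XU)$. We apply \eqref{c2} to them, with $t=q$
and $t=p$, and find
\[
|\gamma_i'(0)|\le C\Lambda\,,\qquad
|\gamma_i'(h)-\gamma_i'(0)|\le C\Lambda|h|^\sigma,\qquad i=1,2\,.
\]
Put $\kappa=2\gamma_2'(0)-\gamma_1'(0)$. Then \eqref{ident} shows that
\[
|\kappa|\le C\Lambda\,,\qquad
|G(h)-\kappa h^2|\le C\Lambda h^{2+\sigma}\quad\text{for }0<h\le1\,.
\]
Along a sequence $h\to0$ we have $\delta_hA/h\to XA$ a.e. Hence
$E\le\kappa$, by Fatou's lemma. As $G\ge0$, it follows that
\[
\int_\epsilon^\infty\frac{h^2E-G(h)}{h^{3+b}}\,dh\le
C\Lambda\int_0^1h^{\sigma-b-1}dh+\kappa\int_1^\infty h^{-1-b}dh\le C\Lambda\,.
\]
Theorem \ref{T3} now gives \eqref{Y}.
\end{proof}

\section{The pressure and the normal derivatives: $\mu>0$}
Let $\varrho\in C^\infty(\overline\Om)$ vanish on $\pa\Om$, with
$|\nabla\varrho|=1$ there. The fields $X_i=\nabla\varrho\times e_i$,
$i=1,2,3$, are admissible. Let $X_4,X_5,X_6$ be the fields \eqref{inner},
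with $\zeta=1$ near the compact set $\{|\nabla\varrho|\le\frac12\}$. We
set
\[
|\nabla_*w|=\sum_{i=1}^6|X_iw|\,.
\]
Where $|\nabla\varrho|\le\frac12$, this quantity controls all the first
derivatives of $w$. Elsewhere it controls those in directions orthogonal
to $\nabla\varrho$. For system \eqref{sym}, all the pressure terms below
are to be read as zero.

\begin{lemma}\label{point}
Almost everywhere in $\Om$,
\[
|D^2u|\le C\big(|\nabla_*\nabla u|+T^{2-p}(|\nabla_*\pi|+|f|)\big).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{first} and \eqref{ell}, $S$ belongs to
$W^{1,p}_{loc}(\Om)$. Hence so does $\pi$, and the equations hold a.e. It
suffices to consider a point where $|\nabla\varrho|>\frac12$. Rotate the
coordinates so that $e_3$ is parallel to $\nabla\varrho$ at that point.
All the second derivatives except $\pa^2_{33}u$ are bounded by
$C|\nabla_*\nabla u|$. For \eqref{stokes} the same is true of
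$\pa^2_{33}u_3$, since $\nabla\cdot u=0$.

Let $z=(\pa^2_{33}u_1,\pa^2_{33}u_2,0)$ for \eqref{stokes}, and
$z=\pa_{33}^2u$ for \eqref{sym}. Put
$Z=\frac12(z\otimes e_3+e_3\otimes z)$, so that $|Z|^2\ge\frac12|z|^2$.
By \eqref{ell},
\[
\big|\nabla\cdot S-(S'(A)Z)\,e_3\big|\le CT^{p-2}|\nabla_*\nabla u|\,.
\]
We multiply the equation by $z$ and use \eqref{ell} again. This gives
\[
\tfrac{p-1}2\,T^{p-2}|z|^2\le S'(A)Z\cdot Z\le
C\big(T^{p-2}|\nabla_*\nabla u|+|\nabla_*\pi|+|f|\big)|z|\,.\qedhere
\]
\end{proof}

To estimate $T^{2-p}|\nabla_*\pi|$ we use the linear Stokes problem
\begin{equation}\label{lin}
-\Delta v+\nabla\vartheta=\nabla\cdot g\,,\quad\nabla\cdot v=d\,,\quad
v_{|\pa\Om}=0\,,\quad\int_\Om\vartheta\,dx=0\,.
\end{equation}
We recall three classical facts, valid for $1<t<\infty$; see
\cite[Chapter IV]{G}.
\begin{itemize}
\item[(a)] If $g,d\in L^t(\Om)$ and $\int_\Om d\,dx=0$, then \eqref{lin}
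has a unique solution in $W^{1,t}_0\times L^t$, and
$\|\nabla v\|_t+\|\vartheta\|_t\le C(\|g\|_t+\|d\|_t)$. When $d=0$ we
write $\vartheta=Pg$.
\item[(b)] If $d=0$ and $\nabla\cdot g$ is replaced by $f$, the pressure,
which we call $\pi_f$, satisfies $\|\nabla\pi_f\|_t\le C\|f\|_t$.
\item[(c)] Let $x\in\Om$ and $0<R\le\operatorname{diam}\Om$. If $g$ and
$d$ vanish in $\Om\cap B_R(x)$, then
$|\nabla\vartheta|\le CR^{-1-3/t}(\|\nabla v\|_t+\|\vartheta\|_t)$ in
$\Om\cap B_{R/2}(x)$. This is the scaled form of the local interior and
boundary estimates.
\end{itemize}
The pair $(0,\pi)$ solves the linear Stokes problem with right-hand side
$\nabla\cdot S+f$. Hence, by uniqueness,
\begin{equation}\label{split}
\pi=PS+\pi_f\,.
\end{equation}

\begin{lemma}\label{high}
Let $X$ be admissible, $1<q<\infty$ and $g,\,Xg\in L^q(\Om)$. Then
$\|XPg\|_q\le C(\|Xg\|_q+\|g\|_q)$.
\end{lemma}

\begin{proof}
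Let $(v,\vartheta)$ solve \eqref{lin} with $d=0$, and let $|h|\le1$. A
change of variables in the weak formulation shows that
$(v\circ\Phi_h,\vartheta\circ\Phi_h)$ solves \eqref{lin} with data
$g\circ\Phi_h+g_h$ and $d_h$, where
\[
|g_h|+|d_h|\le C|h|\,\big(|g|+|\nabla v|+|\vartheta|\big)\circ\Phi_h\,.
\]
By (a), applied to $(v,\vartheta)$ and to the difference of the two
solutions,
$\|\delta_h\vartheta\|_q\le C(\|\delta_hg\|_q+|h|\,\|g\|_q)$. We divide by
$|h|$ and let $h\to0$.
\end{proof}

The next estimate involves no derivative of $g$. Its proof uses a
maximal function in the manner of Hedberg \cite{H}.

\begin{lemma}\label{low}
Let $g\in L^\infty(\Om)$ with $Pg\in W^{1,1}_{loc}(\Om)$. Let
$\chi\in W^{1,q}(\Om)$, $1<q<\infty$, and assume that $\chi g=0$ a.e. Then
\[
\int_{\{\chi=1\}}|\nabla Pg|^q\,dx\le C\,\|g\|_\infty^q\,\|\nabla\chi\|_q^q\,.
\]
\end{lemma}

\begin{proof}
Fix $1<t<\tau<q$ and $x\in\Om$, and extend $g$ by zero. Let
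$R_k=2^{-k}\operatorname{diam}\Om$ and $B_k=B_{R_k}(x)$. Put
$\alpha_k=R_k^{-1-3/t}\|g\|_{L^t(B_k)}$. Take $J$ so large that
$B_J\subset\Om$, and write
\[
g=g\,1_{B_J}+\sum_{k=0}^{J-1}g\,1_{B_k\setminus B_{k+1}}\,.
\]
By (a) and (c), the image under $P$ of the $k$-th term of the sum has
gradient at most $C\alpha_k$ in $B_{J+1}$. By (a), the mean of
$|P(g1_{B_J})|$ over $B_{J+1}$ is at most $CR_J\alpha_J$. So the mean
oscillation of $Pg$ on $B_{J+1}$ is at most $CR_J\sum_k\alpha_k$. A
function of class $W^{1,1}_{loc}$ is a.e.\ differentiable in the $L^1$
sense. Letting $J\to\infty$, we get
\begin{equation}\label{sum}
|\nabla Pg(x)|\le C\sum_{k\ge0}\alpha_k\qquad\text{for a.e. }x\in\Om\,.
\end{equation}

Extend $\chi$ to $\R^3$ so that
$\|\nabla\chi\|_{L^q(\R^3)}\le C\|\nabla\chi\|_q$. Let
$m=(\mathcal M|\nabla\chi|^\tau)^{1/\tau}$, where $\mathcal M$ is the
Hardy--Littlewood maximal operator. Poincar\'e's inequality, summed over
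dyadic balls, gives
\[
\int_{B_k}|\chi-\chi(x)|^\tau dy\le CR_k^3\,\big(R_k\,m(x)\big)^\tau
\]
at each Lebesgue point $x$ of $\chi$. If $\chi(x)=1$, the integrand equals
$1$ a.e.\ where $g\ne0$. Therefore
\[
\alpha_k\le C\|g\|_\infty\,R_k^{-1}\min\{1,R_k\,m(x)\}^{\tau/t}.
\]
Since $\tau/t>1$, the sum in \eqref{sum} is at most
$C\|g\|_\infty m(x)$. Since $\tau<q$, the maximal theorem gives
$\|m\|_q\le C\|\nabla\chi\|_q$.
\end{proof}

We can now show that the normal derivatives are as integrable as the
tangential ones.

\begin{proposition}\label{normal}
Let $p\le q<\infty$, and assume that $T$ and $|\nabla_*A|$ belong to
$L^q(\Om)$. Then $u\in W^{2,q}(\Om)$, and
\begin{equation}\label{nest}
\mu+\|u\|_{2,q}\le C\Big(\|\nabla_*A\|_q+\|T\|_q
+\big\|T^{2-p}(|f|+|\nabla\pi_f|)\big\|_q\Big).
\end{equation}
\end{proposition}

\begin{proof}
Denote the bracket on the right by $\Theta$. It is finite, by (b) and the
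smoothness of $f$. Korn's inequality, applied to $u$ and to the fields
$X_iu$, gives
\[
\|\nabla u\|_q+\|\nabla_*\nabla u\|_q\le C\Theta\,.
\]
For system \eqref{sym} the result now follows from Lemma \ref{point}.

Consider \eqref{stokes}. For $j\ge0$ set
\[
\lambda_j=2^j\mu\,,\qquad\Om_j=\{\lambda_j\le T<\lambda_{j+1}\}\,,\qquad
y_j=\int_{\Om_j}|D^2u|^q\,dx\,,
\]
and let $y_{-1}=0$. The sets $\Om_j$ cover $\Om$. Fix a smooth function
$0\le\eta\le1$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$.
With a number $L\ge4$ to be chosen, we split
\[
S=S_j^-+S_j^+\,,\qquad S_j^-=\eta(LT/\lambda_j)\,S\,.
\]

\emph{The large part.} We have
\[
|S_j^+|+|\nabla_*S_j^+|\le
CT^{p-2}\big(T+|\nabla_*A|\big)\,1_{\{\lambda_j\le2LT\}}\,.
\]
Since $p<2$, the sum of $\lambda_j^{(2-p)q}$ over all $j$ with
$\lambda_j\le2LT$ is at most $C(LT)^{(2-p)q}$. So Lemma \ref{high} yields
\begin{equation}\label{plus}
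\sum_{j\ge0}\int_{\Om_j}\big(T^{2-p}|\nabla_*PS_j^+|\big)^q\,dx
\le CL^{(2-p)q}\,\Theta^q.
\end{equation}

\emph{The small part.} We claim that, whenever $y_{j-1}$ is finite,
\begin{equation}\label{minus}
\int_{\Om_j}\big(T^{2-p}|\nabla PS_j^-|\big)^q\,dx\le
CL^{-(p-1)q}\,y_{j-1}\,.
\end{equation}
This is clear for $j=0$, because $S_0^-=0$. For $j\ge1$ let
\[
\chi_j=\min\{1,(2T/\lambda_j-1)_+\}\,.
\]
Then $\chi_j=1$ on $\Om_j$, $\chi_jS_j^-=0$, and
$\|\nabla\chi_j\|_q^q\le C\lambda_j^{-q}y_{j-1}$. Moreover
$\|S_j^-\|_\infty\le(\lambda_j/L)^{p-1}$. Lemmas \ref{first} and
\ref{high}, applied with the fields \eqref{inner}, show that
$PS_j^-\in W^{1,p}_{loc}(\Om)$. Hence Lemma \ref{low} bounds the left-hand
side of \eqref{minus} by
\[
C\,\lambda_j^{(2-p)q}\,(\lambda_j/L)^{(p-1)q}\,\lambda_j^{-q}\,y_{j-1}\,.
\]
The powers of $\lambda_j$ cancel, and \eqref{minus} follows.

We combine Lemma \ref{point} with \eqref{split}, \eqref{plus} and
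\eqref{minus}. By induction, each $y_j$ is finite. Further, for every $J$,
\[
\sum_{j\le J}y_j\le CL^{(2-p)q}\,\Theta^q+CL^{-(p-1)q}\sum_{j\le J}y_j\,,
\]
with $C$ independent of $L$ and $J$. We choose $L$ so that
$CL^{-(p-1)q}\le\frac12$, and let $J\to\infty$.
\end{proof}

\section{The $W^{2,q}$-regularity result: $q<3p/2$ and $\mu\ge0$}

\begin{proof}[Proof of Theorem \ref{T2}]
The assumption on $q$ means that $0<\sigma(q)<p-1$, and it implies
$p<q<3$. We may decrease $\sigma$ so that $\sigma(q)<\sigma<p-1$. In the
first two steps $\mu>0$ and $f$ is smooth. For $2<\beta<p+1$ we set
\[
Y_\beta=\int_\Om T^{p-\beta}|\nabla_*A|^\beta\,dx\,,
\]
which is finite by Proposition \ref{tang}. For $p\le t<3$, H\"older's
inequality gives
\begin{equation}\label{hold}
\|\nabla_*A\|_{\bar t}\le Y_\beta^{1/\beta}\,\|T\|_{t^*}^{1-p/\beta},
\qquad\frac1{\bar t}=\frac1\beta+\Big(1-\frac p\beta\Big)\Big(\frac1t-\frac13\Big).
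\end{equation}
Note that $\bar t\le t^*$. The map $1/t\mapsto1/\bar t$ is an increasing
affine contraction. Its fixed point corresponds to
$t_\beta=3p/(3+p-\beta)>p$, that is, to $\sigma(t_\beta)=\beta-2$.

\smallskip
\emph{Finiteness of the norm.} Choose $\beta\in(2+\sigma(q),p+1)$, so that
$q<t_\beta<3$. By Lemma \ref{first} and Proposition \ref{normal},
$u\in W^{2,p}(\Om)$. Suppose that $u\in W^{2,t}(\Om)$ for some
$t\in[p,t_\beta)$. Then $T\in L^{t^*}(\Om)$, so \eqref{hold} and
Proposition \ref{normal} give $u\in W^{2,\bar t}(\Om)$. The exponents
obtained by iteration increase to $t_\beta$. After finitely many steps,
$u\in W^{2,q}(\Om)$.

\smallskip
\emph{The estimate.} Let $K=\mu+\|u\|_{2,q}$, so that
$\|T\|_{q^*}\le CK$. Now take $\beta=2+\sigma(q)$. Then \eqref{hold} holds
with $t=\bar t=q$. By interpolation,
$\|T\|_q\le CN^\theta K^{1-\theta}$ for some $\theta\in(0,1)$. Since
$\frac1q=\frac{2-p}{q^*}+\frac1{r(q)}$, the last term in \eqref{nest} is
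at most $CK^{2-p}\|f\|_{r(q)}$, by (b). Therefore
\[
K\le C\big(Y_\beta^{1/\beta}K^{1-p/\beta}+N^\theta K^{1-\theta}
+K^{2-p}\|f\|_{r(q)}\big).
\]
By Young's inequality, $K^p\le C(Y_\beta+N^p+\|f\|_{r(q)}^{p'})$. We
insert \eqref{Y} and get
\[
K^p\le C\big(\|f\|_{\sigma,q'}K+N^{p-1-\sigma}K^{1+\sigma}
+N^p+\|f\|_{r(q)}^{p'}\big).
\]
As $1+\sigma<p$, the powers of $K$ on the right can be absorbed. Finally,
$q>p$ implies $r(q)\ge(p^*)'$, so $N$ is controlled by \eqref{energy}.
This proves \eqref{main}.

\smallskip
\emph{The general case.} Choose smooth $f_k\to f$ in
$W^{\sigma,q'}(\Om)\cap L^{r(q)}(\Om)$, and let $\mu_k=\mu+1/k$. By
\eqref{main}, the corresponding solutions are bounded in $W^{2,q}(\Om)$. A
subsequence converges weakly in this space and strongly in
$W^{1,p}(\Om)$. The stresses then converge in $L^{p'}(\Om)$, so the limit
satisfies \eqref{weak} and coincides with $u$. Estimate \eqref{main}
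follows by lower semicontinuity. If $\mu>0$, then
$\nabla\pi=f+\nabla\cdot S\in L^q(\Om)$, by \eqref{ell} and $r(q)\ge q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1} and of Corollary \ref{C1}]
If $\frac43<p<2$, we may take $q=2$ in Theorem \ref{T2}. Then
$\sigma(2)=1-\frac p2$, $r(2)=\frac6{p+1}$, and
$W^{\sigma,2}(\Om)\subset L^{r(2)}(\Om)$. This gives Theorem \ref{T1}.

As for the corollary, $W^{1,2}(\Om)\subset L^{r(q)}(\Om)$ because
$r(q)\le3$. Moreover $W^{1,2}(\Om)\subset W^{\sigma,q'}(\Om)$ for
$0<\sigma<\min\{1,\frac52-\frac3q\}$. At $q=\frac{3p}2$ this minimum
exceeds $\sigma(q)=p-1$. Hence Theorem \ref{T2} applies for all $q$
slightly below $\frac{3p}2$. The remaining claims are Sobolev embeddings.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C2}]
We may take $\sigma$ as close to $1-\frac p2$ as we wish. Let
$V=V_p\cap W^{7/4,2}(\Om)$. For $v\in V$ we have
\[
\|(v\cdot\nabla)v\|_{\sigma,2}\le C\|v\otimes v\|_{1+\sigma,2}
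\le C\|v\|_\infty\|v\|_{1+\sigma,2}\,.
\]
Let $\mathcal Tv$ be the solution of \eqref{stokes}, \eqref{bc} with force
$f-(v\cdot\nabla)v$. By Theorem \ref{T1} and uniqueness, the map
$\mathcal T:V\to V$ is compact and continuous. By Schaefer's fixed point
theorem, it suffices to bound the solutions of $v=\tau\mathcal Tv$,
$0\le\tau\le1$.

For such a $v$, the field $u=\mathcal Tv$ solves \eqref{stokes} with force
$f-\tau^2(u\cdot\nabla)u$. Testing with $u$ bounds $\|u\|_{1,p}$ by the
data. It therefore bounds $u$ in $L^{p^*}(\Om)$ and in
$W^{5/2-3/p,2}(\Om)$. Interpolation with $W^{2,2}(\Om)$ gives
\[
\|u\|_\infty\|u\|_{1+\sigma,2}\le c\,\|u\|_{2,2}^\theta\,,\qquad
\theta=\frac{6-2p}{6-p}+\frac{6-3p+2p\sigma}{6-p}\,,
\]
with $c$ depending on the data. For $\sigma=1-\frac p2$, the inequality
$\theta<p-1$ is equivalent to $p>\frac95$. Hence it holds for our choice
of $\sigma$. Theorem \ref{T1} gives
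$\|u\|_{2,2}^{p-1}\le c\,(1+\|u\|_{2,2}^\theta)$, and the required bound
follows.
\end{proof}

\section{Appendix}
Here we construct the measure $\Pi$ of \eqref{R1}--\eqref{R3}. Let
$s=2-p$. We first show that there is a finite measure $\nu$ on
$(0,\infty)$, with positive density and depending only on $p$, such that
\begin{equation}\label{mix}
(1+t)^{-s}=\int_0^\infty(m^2+t^2)^{-s/2}\,d\nu(m)\,,\qquad t\ge0\,.
\end{equation}
For $t>0$ put $y=m-t/m$, a substitution which goes back to Boole. Then
$(1+m^2)(m^2+t^2)=m^2(y^2+(1+t)^2)$, and so
\[
F(t):=\int_0^\infty\frac{(m^2+t^2)^{-s/2}\,m^s}{(1+m^2)^{1+s/2}}\,dm
=\int_0^\infty\big(y^2+(1+t)^2\big)^{-s/2}\frac{dm}{1+m^2}\,.
\]
The change $m\to t/m$ preserves $y^2$ and turns $dm/(1+m^2)$ into
$t\,dm/(m^2+t^2)$. The sum of these two measures is
$(1+t)\,dy/(y^2+(1+t)^2)$. Hence
\[
F(t)=\frac{1+t}2\int_\R\big(y^2+(1+t)^2\big)^{-1-s/2}dy=F(0)\,(1+t)^{-s}.
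\]
This is \eqref{mix}, with $d\nu=F(0)^{-1}m^s(1+m^2)^{-1-s/2}dm$.

Next, let $\Sigma$ be the unit sphere of $\R^{10}$. By homogeneity and
rotation invariance,
\begin{equation}\label{ridge}
|\xi|^{p-2}\xi=c_p\int_\Sigma\phi(\xi\cdot n)\,n\,dn\,,\qquad\xi\in\R^{10},
\end{equation}
with $c_p>0$. Write $n=(e,n_{10})$, where $e\in\R^9$. We define $\Pi$ as
the image of $c_p\,dn\,d\nu(m)$ under the map
$(n,m)\mapsto(e,\mu\,m\,n_{10})$. Take $\xi=(A,\mu m)$ in \eqref{ridge},
keep the first nine components, and integrate in $m$. By \eqref{mix}
with $t=|A|/\mu$,
\[
S(A)=\int\phi(A\cdot e+t)\,e\,d\Pi(e,t)\,.
\]
The integral converges absolutely, since $\int m^{p-1}d\nu<\infty$. This
proves \eqref{R1}.

The right-hand side of \eqref{R2} is continuous in $A$. Indeed,
$\int_\Sigma\phi'(\xi\cdot n)\,n\otimes n\,dn$ is finite, rotation
equivariant and homogeneous of degree $-s$, hence continuous for
$\xi\neq0$; moreover $\int m^{-s}d\nu<\infty$. Thus \eqref{R2} follows by
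writing $(S(A+\tau B)-S(A))\cdot B$ as an integral along the segment,
using Tonelli's theorem, and differentiating at $\tau=0$.

Finally, for $m\le1$ we have $|A\cdot e+\mu\,m\,n_{10}|\le\mu+|A|$. Since
$p-\beta<0$, the integral in \eqref{R3} is at least
\[
c_p\,\nu\big((0,1]\big)\,(\mu+|A|)^{p-\beta}\int_\Sigma|B\cdot e|^\beta\,dn\,.
\]
The last integral is a positive multiple of $|B|^\beta$, which proves
\eqref{R3}.

\begin{thebibliography}{99}
\bibitem{B1} H. Beir\~ao da Veiga, Navier--Stokes equations with shear
thinning viscosity. Regularity up to the boundary, J. Math. Fluid Mech.
11 (2009).
\bibitem{B2} H. Beir\~ao da Veiga, On the global regularity of shear
thinning flows in smooth domains, J. Math. Anal. Appl. 349 (2009).
\bibitem{BC} H. Beir\~ao da Veiga, F. Crispo, On the global regularity for
nonlinear systems of the $p$-Laplacian type, arXiv preprint, August 2010.
\bibitem{BCG} H. Beir\~ao da Veiga, F. Crispo, C. R. Grisanti, On the
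reduction of PDE's problems in the half-space, under the slip boundary
condition, to the corresponding problems in the whole space,
arXiv:1008.3252.
\bibitem{BKR} H. Beir\~ao da Veiga, P. Kaplick\'y, M. R\r{u}\v{z}i\v{c}ka,
Boundary regularity of shear thickening flows, J. Math. Fluid Mech. 13
(2011).
\bibitem{Be} L. C. Berselli, On the $W^{2,q}$-regularity of incompressible
fluids with shear-dependent viscosities: the shear-thinning case, J. Math.
Fluid Mech. 11 (2009).
\bibitem{BR1} L. C. Berselli, M. R\r{u}\v{z}i\v{c}ka, Global regularity
properties of steady shear thinning flows, arXiv:1607.06297.
\bibitem{BR2} L. C. Berselli, M. R\r{u}\v{z}i\v{c}ka, Global regularity for
systems with $p$-structure depending on the symmetric gradient,
arXiv:1712.02649.
\bibitem{BCC} A. Blanchet, V. Calvez, J. A. Carrillo, Convergence of the
mass-transport steepest descent scheme for the subcritical
Patlak--Keller--Segel model, SIAM J. Numer. Anal. 46 (2008).
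\bibitem{CC} A. C\'ordoba, D. C\'ordoba, A maximum principle applied to
quasi-geostrophic equations, Comm. Math. Phys. 249 (2004).
\bibitem{CG} F. Crispo, C. R. Grisanti, On the existence, uniqueness and
$C^{1,\gamma}(\overline\Om)\cap W^{2,2}(\Om)$ regularity for a class of
shear-thinning fluids, J. Math. Fluid Mech. 10 (2008).
\bibitem{CM} F. Crispo, P. Maremonti, A high regularity result of
solutions to modified $p$-Stokes equations, Nonlinear Anal. 118 (2015).
\bibitem{G} G. P. Galdi, \emph{An Introduction to the Mathematical Theory
of the Navier--Stokes Equations. Steady-State Problems}, 2nd ed.,
Springer, 2011.
\bibitem{H} L. I. Hedberg, On certain convolution inequalities, Proc.
Amer. Math. Soc. 36 (1972).
\bibitem{KMS} P. Kaplick\'y, J. M\'alek, J. Star\'a,
$C^{1,\alpha}$-solutions to a class of nonlinear fluids in two dimensions:
stationary Dirichlet problem, Zap. Nauchn. Sem. POMI 259 (1999).
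\bibitem{LM} M. Langer, V. Maz'ya, On $L^p$-contractivity of semigroups
generated by linear partial differential operators, J. Funct. Anal. 164
(1999).
\bibitem{LS} D. Li, Y. Sire, Remarks on the Bernstein inequality for
higher order operators and related results, Trans. Amer. Math. Soc. 376
(2023).
\bibitem{MNR} J. M\'alek, J. Ne\v{c}as, M. R\r{u}\v{z}i\v{c}ka, On weak
solutions to a class of non-Newtonian incompressible fluids in bounded
three-dimensional domains: the case $p\ge2$, Adv. Differential Equations 6
(2001).
\bibitem{NW} J. Naumann, J. Wolf, Interior differentiability of weak
solutions to the equations of stationary motion of a class of
non-Newtonian fluids, J. Math. Fluid Mech. 7 (2005).
\end{thebibliography}
\end{document}
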